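\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\TT{\mathcal T}\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cD{\mathcal D}\def\cE{\mathcal E}\def\cG{\mathcal G}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cN{\mathcal N}\def\cP{\mathcal P}
\def\cQ{\mathcal Q}\def\cR{\mathcal R}\def\cS{\mathcal S}\def\cU{\mathcal U}
\def\cV{\mathcal V}\def\QQ{\mathbb Q}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
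\DeclareMathOperator{\Cone}{Cone}\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Id}{Id}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\HH}{HH}\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\HN}{HN}\DeclareMathOperator{\res}{res}
\newcommand{\lot}{\otimes^{\mathbf L}}

\begin{document}

\title[Serre duality, (TR4) and dg enhancements]{Serre duality, the octahedral axiom and the existence of dg enhancements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic zero, every Ext-finite Calabi--Yau category of positive dimension which has a strong generator and satisfies (TR1)--(TR3) is an algebraic triangulated category. The same holds whenever the lower Serre dimension exceeds $1/3$. Over any field, the octahedral axiom (TR4) is redundant for a Hom-finite category with Serre functor $S$ in which all morphisms $X\to\Sigma^{-1}S^3X$ are nilpotent.
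\end{abstract}

\maketitle

\section{Introduction}

A \emph{pretriangulated category} is an additive category $\TT$ with an autoequivalence $\Sigma$ and a class of exact triangles subject to (TR1)--(TR3). It is \emph{triangulated} if the octahedral axiom (TR4) holds as well. It is \emph{algebraic} if it has a dg enhancement \cite{BK91}, that is, if it is equivalent, together with its suspension and exact triangles, to the homotopy category of a dg category with shifts and cones. So we have
\[
\text{algebraic}\ \Longrightarrow\ \text{triangulated}\ \Longrightarrow\ \text{pretriangulated}.
\]
Neither implication can be reversed. Triangulated categories without any enhancement were found in \cite{MSS07}, over a field of characteristic zero in \cite{RV20}, and among Hom-finite categories over a field in \cite{DM26a,HL26}. The independence of (TR4), conjectured by Keller and Neeman, was established by Chen, Ivanov, Liu, Lu, Sosnilo and Zhang \cite{CILLSZ}; see also \cite{HL26}. These counterexamples leave the following problem.

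\vskip 5pt
\noindent{\bf Problem}. \emph{Which familiar properties of a pretriangulated category force it to be triangulated, or even algebraic?}
\vskip 5pt

We show that the finiteness and duality properties of the derived category of a smooth projective variety are enough. Let $k$ be a field and $\TT$ a $k$-linear pretriangulated category. It is \emph{Ext-finite} if $\bigoplus_i\Hom(X,\Sigma^iY)$ is always finite dimensional. An object $G$ is a \emph{strong generator} \cite{BV03} if for some $r$, every object is obtained from $G$ by shifts, finite sums, summands and at most $r$ cones. A \emph{Serre functor} is a $k$-linear autoequivalence $S$ with a bifunctorial isomorphism $\Hom(X,Y)\cong \Hom_k(\Hom(Y,SX),k)$. The \emph{lower Serre dimension} \cite{EL21} is
\[
\liminf_{n\to\infty}\ -\tfrac1n\sup\{\,i\mid \Hom(G,\Sigma^iS^nG)\neq0\,\}.
\]
It equals $d$ if $S\cong\Sigma^d$, and also for a smooth projective variety of dimension $d$.

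Here is our main result.

\begin{theorem}\label{thm:A}
Let $k$ be a field of characteristic zero, and let $\TT$ be an Ext-finite $k$-linear pretriangulated category with a strong generator and a Serre functor. If the lower Serre dimension of $\TT$ is greater than $1/3$, then $\TT$ is an algebraic triangulated category.
\end{theorem}

The enhancement that we construct is a dg category over $\QQ$. It can be chosen $k$-linear when $k$ is algebraic over $\QQ$; we do not claim this for other fields.

For the octahedral axiom alone, much less is needed. Given an endofunctor $F$, we call a morphism $x\colon X\to FX$ \emph{nilpotent} if $x^n:=F^{n-1}(x)\circ\cdots\circ F(x)\circ x$ vanishes for some $n$.

\begin{theorem}\label{thm:B}
Let $k$ be any field, and let $\TT$ be a Hom-finite $k$-linear pretriangulated category with a Serre functor $S$. If every morphism $X\to\Sigma^{-1}S^3X$ is nilpotent, then $\TT$ satisfies {\rm(TR4)}.
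\end{theorem}

\begin{corollary}\label{cor:CY}
Let $\TT$ be an Ext-finite pretriangulated category over $k$ with a Serre functor such that $S^p\cong\Sigma^q$ as additive functors, where $p>0$.
\begin{enumerate}[\rm(1)]
\item If $q/p\neq1/3$, then $\TT$ is triangulated.
\item If $q/p>1/3$, $\operatorname{char}k=0$ and $\TT$ has a strong generator, then $\TT$ is algebraic.
\end{enumerate}
\end{corollary}

In particular, (TR4) is redundant for Ext-finite Calabi--Yau categories of every integer dimension. The number $1/3$ arises because, on the stable category of coherent functors on $\TT$, the cube of the Serre functor is $\Sigma^{-1}S^3$. The gemstones of \cite{CILLSZ} are fixed points of that Serre functor; see Remark~\ref{rem:gem}.

The closest earlier results are as follows. Pretriangulated structures are classified by Heller parameters \cite{Hel68}. Necessary and sufficient conditions for (TR4) were given by He and Le \cite{HL26} and by D\'iaz Cabrera and Muro \cite{DM26b}. Both ask for the vanishing of an obstruction for every diagram of a certain shape, and \cite{HL26} uses Serre traces to detect nonzero obstructions. The hypothesis of Theorem~\ref{thm:B} does not mention the exact triangles at all. Muro \cite{Mur20} identified the first obstructions to an enhancement, starting with the problem of lifting the Heller parameter to Hochschild cohomology. For categories with finitely many indecomposable objects, he constructed enhancements from a periodicity of bimodules \cite{Mur22}. The last step of our proof is his argument. What is new is that, under the hypotheses of Theorem~\ref{thm:A}, the lift and the periodicity exist automatically.

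The idea is that Serre duality turns a Heller parameter into a trace function on twisted endomorphisms. By Thomason's theorem on dense subcategories \cite{Tho97}, every trace function is additive on nilpotent twisted endomorphisms, and this gives (TR4). Additivity also makes the Heller parameter a linear form on a Grothendieck group. We extend Goodwillie's theorem \cite{Goo86} to categories with a coarse weight structure, and deduce that the relevant part of this group is a Hochschild homology group. Dualizing gives the lift.

Section~\ref{sec:trace} treats trace functions, and Section~\ref{sec:TR4} proves Theorem~\ref{thm:B}. In Section~\ref{sec:coarse} we compare trace functions with Hochschild homology. Section~\ref{sec:weights} shows that this comparison applies to coherent functors on $\TT$, and Section~\ref{sec:lift} uses it to lift the Heller parameter. Theorem~\ref{thm:A} is proved in Section~\ref{sec:main}, and Section~\ref{sec:ex} contains examples.

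Apart from module categories and their derived categories, all categories are small. Replacing $\TT$ by an equivalent category, we assume that $\Sigma$ is an automorphism. The shift in any other category is written $[1]$. To avoid a clash of terminology, a dg category with shifts and cones is called \emph{stable}. For such a category $\cC$, the symbol $\Hom$ refers to $H^0\cC$.

\section{Trace functions and nilpotent twisted endomorphisms}\label{sec:trace}

In this section, $\cC$ is a stable dg category and $\Phi$ is a dg endofunctor of $\cC$.

\begin{definition}
A \emph{trace function} for $\Phi$ is a family of additive maps $t\colon\Hom(X,\Phi X)\to V$ to an abelian group $V$, such that
\[
t(g\circ f)=t(\Phi(f)\circ g)\qquad\text{for all } f\colon X\to Y,\ g\colon Y\to\Phi X .
\]
The target of the universal trace function is denoted by $\Tr(\cC,\Phi)$.
\end{definition}

This definition involves only the additive category $H^0\cC$, not its triangles.

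Let $M$ be the bimodule $\cC(-,\Phi-)$ and $\cE=\cC\ltimes M[-1]$ the trivial extension. The dg category $\End(\cC,\Phi)$ has as objects the pairs $(X,x)$ with $x\colon X\to\Phi X$ closed of degree zero. The morphisms $(X,x)\to(Y,y)$ are the elements $(f,h)$ of $\cE(X,Y)$, with the composition of $\cE$ and the differential twisted by $f\mapsto yf-\Phi(f)x$. This dg category is stable: the cone of $(f,h)$ is $\Cone(f)$, equipped with the triangular matrix with entries $x[1]$, $\pm h$ and $y$. The pairs $(X,0)$ form a full subcategory equal to $\cE$. Let $\cN_0$ be the strictly full triangulated subcategory of $H^0\End(\cC,\Phi)$ which they generate, and $\cN$ its closure under summands.

\begin{proposition}\label{prop:additive}
\begin{enumerate}[\rm(1)]
\item If $x$ is nilpotent in $H^0\cC$, then $(X,x)$ lies in $\cN$.
\item For every trace function $t$ and every exact triangle $(X,x)\to(Y,y)\to(Z,z)\to$ in $\cN$, we have $t(y)=t(x)+t(z)$.
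\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider $(x,0)\colon(X,x)\to(\Phi X,\Phi x)$. The structure map of its cone is null-homotopic, a homotopy being the identity of $\Phi X$. Homotopic structure maps give isomorphic pairs, so this cone lies in $\cN_0$. Hence so does the cone of $(x^n,0)$ for each $n$. The kernel of the forgetful functor to $H^0\cC$ has square zero, because its elements have representatives $(0,h)$. So if $x^n=0$ in $H^0\cC$, then $(x^{2n},0)$ is null-homotopic, and $(X,x)[1]$ is a summand of its cone.

(2) The trace identity shows that $t(x)$ depends only on the isomorphism class of $(X,x)$ and is additive on direct sums. Consider first a triangle $(W,0)\to(Y,y)\to(Z,z)\to$. Up to isomorphism, $Y$ is a degreewise split extension of $Z$ by $W$, and $y$ vanishes on $W$ and induces $z$. Thus $y=g\circ p$, where $p\colon Y\to Z$ is the projection and $\Phi(p)\circ g=z$. So $t(y)=t(z)$. Every object of $\cN_0$ is an iterated extension of pairs $(W,0)$, and therefore $t$ vanishes on $\cN_0$.

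By \cite[Lemma~2.2]{Tho97}, an object of $\cN$ lies in the dense subcategory $\cN_0$ as soon as its class in $K_0(\cN)$ is zero. For an exact triangle $A\to B\to C\to$ in $\cN$, this applies to $A\oplus C\oplus B[1]$ and to $B\oplus B[1]$. So $t$ vanishes on both, and we subtract.
\end{proof}

\section{Heller parameters and the octahedral axiom}\label{sec:TR4}

In this section we prove Theorem~\ref{thm:B}. Let $\TT$ be a Hom-finite pretriangulated category over $k$ with a Serre functor $S$.

The category $\cA={\rm mod}(\TT)$ of coherent functors, which we call modules, is a Frobenius abelian category whose projective objects are the summands of representable functors \cite[Proposition~2.5]{GKO13}. We identify $\TT$ with the representable functors. Let $\cC$ be the dg category of those complexes over $\TT$ which are acyclic in $\cA$. The functor $Z^0$ is an equivalence from $H^0\cC$ to the stable category $\underline{\cA}$. Autoequivalences of $\TT$ act termwise on $\cC$, and $\Phi=S[-1]$ induces a Serre functor of $H^0\cC$; see \cite[Lemma~5.3]{GKO13}. Thus there is a $k$-valued trace function $\tr$ for $\Phi$ such that the pairings
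\[
\Hom(P,Q)\times\Hom(Q,\Phi P)\longrightarrow k,\qquad (f,g)\longmapsto\tr(g\circ f)
\]
are perfect.

Define a dg automorphism $\Theta$ of $\cC$ by $(\Theta P)^n=\Sigma P^{n-3}$, with no signs on differentials or morphisms. Complexes and maps fixed by $\Theta$ are called \emph{periodic}. A periodic complex is \emph{distinguished} if the triangle $P^0\to P^1\to P^2\to\Sigma P^0$ is exact. By (TR2), if $P$ is distinguished then so is $P[1]$.

We use the Heller parameter \cite[Section~16]{Hel68} in the following form; compare \cite[Lemma~4.1]{CILLSZ} and \cite{DM26b}.

\begin{lemma}\label{lem:Heller}
There is a natural isomorphism $\delta\colon\Id\to\Theta$ on $H^0\cC$ such that a periodic complex $P\in\cC$ is distinguished if and only if $\delta_P=1$.
\end{lemma}

\begin{proof}
Every $P\in\cC$ is homotopy equivalent to the distinguished complex obtained by completing $d^0$ to an exact triangle. By (TR3), a chain map between distinguished complexes agrees in degrees $0$ and $1$ with a periodic one, and so is homotopic to it. Hence the identity maps of the distinguished complexes extend uniquely to a natural isomorphism $\delta$.

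Let $P$ be periodic with $\delta_P=1$. Take a distinguished $Q$ with the same $d^0$, and a chain map $\varphi\colon P\to Q$ with $\varphi^0=\varphi^1=1$. By naturality, $\varphi$ is homotopic to $\Theta\varphi$. So $\varphi^3-1=d_Q^2s+s'd_P^3$ for some $s,s'$. Then $(1,1,\varphi^2-sd^2_P)$ is a morphism of triangles, and it is invertible by the five lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $f\colon P\to Q$ be a periodic chain map between distinguished complexes. By Neeman's criterion \cite[Proposition~1.4.6]{Nee01}, it suffices to find a periodic chain map $f'$ which agrees with $f$ in degrees $0,1$ and has a distinguished cone. Put $R=\Cone(f)$, with its maps $i\colon Q\to R$ and $p\colon R\to P[1]$. Put $\Psi=\Theta^{-1}\Phi$.

\vskip3pt
\emph{Step 1.} We claim that all morphisms $X\to\Phi X$ and $X\to\Psi X$ in $H^0\cC$ are nilpotent. This property of a functor depends only on its isomorphism class, and it follows from the same property of its cube. On $H^0\cC$ we have $\Id\cong\Theta\cong\Sigma[-3]$, so $\Psi\cong\Phi$ and $\Phi^3\cong\Sigma^{-1}S^3$. By hypothesis, a chain map $X\to\Sigma^{-1}S^3X$ has a power which vanishes in degree $0$. This power vanishes on $Z^0$, so it is null-homotopic.

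\vskip3pt
\emph{Step 2.} We claim that $\delta_R-1=i\circ h\circ p$ for some $h\colon P[1]\to Q$. In the language of \cite{CILLSZ}, $\delta_R-1$ is a lightning flash. The transpose of $h\mapsto ihp$ under Serre duality is $z\mapsto\Phi(p)zi$. So we have to show that
\[
\tr(z\circ\delta_R)=\tr(z)\qquad\text{for all } z\colon R\to\Phi R\text{ with }\Phi(p)zi=0 .
\]
Such a $z$ is represented by a triangular matrix, with diagonal entries $x\colon P[1]\to\Phi P[1]$ and $y\colon Q\to\Phi Q$. This gives an exact triangle $(Q,y)\to(R,z)\to(P[1],x)\to$ in $H^0\End(\cC,\Phi)$. Applying $\Theta^{-1}$ to $x,y,z$ gives one in $H^0\End(\cC,\Psi)$. By the naturality of $\delta$, the rule $w\mapsto\tr(\Theta(w)\circ\delta_X)$, for $w\colon X\to\Psi X$, is a trace function for $\Psi$. Using Step 1 and Proposition~\ref{prop:additive} twice, we obtain
\[
\tr(z\circ\delta_R)=\tr(y\circ\delta_Q)+\tr(x\circ\delta_{P[1]})=\tr(y)+\tr(x)=\tr(z).
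\]

\vskip3pt
\emph{Step 3.} For a family $s=(s^n\colon P^{n+1}\to Q^n)$, write $\theta_s=\left(\begin{smallmatrix}1&0\\ s&1\end{smallmatrix}\right)$. By Step 2, $\delta_R$ is represented by $\theta_h$, where $dh+hd=0$. There is a unique family $s$ with
\[
s^{-1}=s^0=s^1=0\quad\text{and}\quad s-\Theta s=h .
\]
Then $f'=f-ds-sd$ is periodic and agrees with $f$ in degrees $0$ and $1$. Moreover, $\theta_s$ is an isomorphism from $R$ to $R'=\Cone(f')$. By naturality,
\[
\delta_{R'}=\Theta(\theta_s)\circ\theta_h\circ\theta_s^{-1}=\theta_{\Theta s+h-s}=1 .
\]
So $R'$ is distinguished by Lemma~\ref{lem:Heller}.
\end{proof}

\begin{remark}\label{rem:gem}
A gemstone $X\in\underline\cA$ has an almost-vanishing endomorphism \cite[Definition~5.3]{CILLSZ}, so there is an isomorphism $X\to\Phi X$. The proof above shows that, in the presence of a Serre functor, every failure of (TR4) requires a non-nilpotent morphism $X\to\Phi X$ in $\underline\cA$.
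\end{remark}

\section{Coarse weight structures and Hochschild homology}\label{sec:coarse}

In this section, dg categories and Hochschild complexes are taken over $\QQ$. Let $\cC$ be any stable dg category, and let $\Phi$ be a dg endofunctor which is a quasi-equivalence. We write $\HH(\cC,\Phi)$ for the Hochschild complex with coefficients in $M=\cC(-,\Phi-)$. Regarding $x\colon X\to\Phi X$ as a $0$-cycle defines a canonical map $\Tr(\cC,\Phi)\to\HH_0(\cC,\Phi)$.

For a class $\cP$ of objects, put $\cP^\perp=\{Y\mid\Hom(\cP,Y)=0\}$.

\begin{definition}\label{def:coarse}
A \emph{coarse weight structure} of defect $c\geq0$ on $\cC$ is a class $\cP$ of objects of $H^0\cC$, closed under isomorphisms and $[-1]$, with the following properties.
\begin{enumerate}
\item[(C1)] Each $X$ fits into an exact triangle $P\to X\to Y\to$ with $P\in\cP[c]$ and $Y\in\cP^\perp$.
\item[(C2)] Each $X$ lies in $\cP[n]\cap\cP^\perp[-n]$ for $n\gg0$.
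\end{enumerate}
We call $\Phi$ \emph{expanding} if there are a coarse weight structure $\cP$, an integer $b\geq0$ and a real number $\varepsilon>0$ such that
\[
\Phi\cP\subseteq\cP[b]\quad\text{and}\quad\Phi^{-n}\cP\subseteq\cP[\lfloor b-\varepsilon n\rfloor]\quad\text{for all }n\geq0 .
\]
\end{definition}

For $c=0$, the classes $w_{\geq1}=\cP^\perp$ and $w_{\leq0}={}^\perp(\cP^\perp)$ form a bounded weight structure \cite{Bon10}; we write $w_{\leq n}=w_{\leq0}[n]$ and $w_{\geq n}=w_{\geq1}[n-1]$. The general notion is modelled on Neeman's approximability \cite{Nee21}; compare also the weak structures with defect in \cite{NP26}. If $\Phi$ is expanding, then $\Hom(X,\Phi^nX)=0$ for $n\gg0$ by (C2), so all morphisms $X\to\Phi X$ are nilpotent.

\begin{theorem}\label{thm:trace}
If $\Phi$ is expanding and $H^0\cC$ has split idempotents, then the canonical map $\Tr(\cC,\Phi)\to\HH_0(\cC,\Phi)$ is bijective.
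\end{theorem}

The proof follows the principle of \cite{DMc94} that Hochschild homology is the linear part of the $K$-theory of twisted endomorphisms. Let $E$ be the fibre of the Goodwillie--Jones trace $K\otimes\QQ\to\HN$ from nonconnective $K$-theory to negative cyclic homology. We use three known facts.

\begin{enumerate}
\item[(K1)] $E$ is a localizing invariant: it inverts Morita equivalences and sends exact sequences of dg categories to fibre sequences; see \cite[Section~3]{LT19}.
\item[(K2)] $E$ inverts every map of connective dg algebras which is surjective on $H^0$ with nilpotent kernel \cite{Goo86}.
\item[(K3)] Let $\cR=\bigoplus_{n\geq0}\cR_n$ be a dg category with an auxiliary grading, and let a tilde denote the complement to the value of an invariant on $\cR_0$. Then the reduced periodic cyclic homology of $\cR$ vanishes, so that $\widetilde{\HN}_i(\cR)\cong\widetilde{\HC}_{i-1}(\cR)$. The map from this group to $\widetilde{\HH}_i(\cR)$ is Connes' operator $B$, and it is injective. This is the homotopy formula of \cite{Goo85} for the grading derivation.
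\end{enumerate}
By (K3), $\widetilde E$ commutes with filtered unions.

Let $\cC[\Phi]$ be the tensor category of $M$ over $\cC$. It has the same objects as $\cC$, and its morphism complexes $\bigoplus_{n\geq0}\cC(X,\Phi^nY)$ are graded by $n$.

\begin{proposition}\label{prop:Goodwillie}
If $\Phi$ is expanding, then $\widetilde E(\cC[\Phi])=0$.
\end{proposition}

\begin{proof}
Choose an integer $\ell\geq1/\varepsilon$. The class $\bigcup_{n\geq0}\Phi^{-n}\cP[\lfloor n/\ell\rfloor]$ lies between $\cP$ and $\cP[b]$, so it is again a coarse weight structure. Replacing $\cP$ by it and enlarging $b$, we may assume that
\begin{equation}\label{eq:normal}
\Phi\cP\subseteq\cP[b],\qquad\Phi^{-1}\cP\subseteq\cP,\qquad\Phi^{-\ell}\cP\subseteq\cP[-1].
\end{equation}
We prove the assertion under \eqref{eq:normal} by induction on the defect $c$.

\vskip3pt
\emph{Step 1.} Let $c=0$; compare \cite{ES20}. The heart $\cH$ of the weight structure generates $\cC$, so $\cH[\Phi]\subseteq\cC[\Phi]$ is a Morita equivalence. By \eqref{eq:normal}, $\Phi w_{\geq0}\subseteq w_{\geq0}$ and $\Phi^\ell w_{\geq0}\subseteq w_{\geq1}$. Hence for $X,Y\in\cH$ the complex $\cC(X,\Phi^nY)$ is connective, and its $H^0$ vanishes for $n\geq\ell$. So (K2) shows that $\widetilde E$ vanishes on every finite full subcategory of $\cH[\Phi]$, and we pass to the union.

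\vskip3pt
\emph{Step 2.} Let $c>0$. On the derived category $D(\cC)$, the set $\cP$ of compact objects generates a weight structure with $w_{\geq1}=\cP^\perp$ and $w_{\leq0}={}^\perp(\cP^\perp)$, the orthogonals now being taken in $D(\cC)$; see \cite{Pau12}. Extend $\Phi$ to cofibrant dg modules by $-\otimes_\cC M$. The inclusions \eqref{eq:normal} pass to $w_{\leq0}$, so $\Phi^{\pm1}$ preserve objects of bounded weight. The objects of $\cC$ have bounded weight by (C2).

Starting from $\cC$, adjoin shifts, cones, images under $\Phi^{\pm1}$ and a weight decomposition of each object, and repeat this countably often. We obtain a small stable dg category $\cB\supseteq\cC$, on which $w_{\leq0}$ is a coarse weight structure of defect $0$ satisfying \eqref{eq:normal}. So $\widetilde E(\cB[\Phi])=0$ by Step 1.

Let $\cQ=\cB/\cC$ be the dg quotient \cite{Dri04}, with cones adjoined. We claim that
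\begin{equation}\label{eq:defect}
\Hom_\cQ(X,Y)=0\qquad\text{for }X\in\cB\cap w_{\leq0},\ Y\in\cB\cap w_{\geq c}.
\end{equation}
Such a morphism is represented by $X\to Y'$, where $Y'$ is the cone of a map $C\to Y$ with $C\in\cC$. By (C1) there is a triangle $P\to C\to C'\to$ in $H^0\cC$ with $P\in w_{\leq c-1}$ and $C'\in w_{\geq0}$. Since $\Hom(P,Y)=0$, the map $C\to Y$ factors through $C'$. The cone $Y''$ of $C'\to Y$ lies in $w_{\geq1}$, and there is a map $Y'\to Y''$ which becomes invertible in $\cQ$. As $\Hom(X,Y'')=0$, the claim follows.

By \eqref{eq:defect}, the image of $\cB\cap w_{\leq0}$ is a coarse weight structure of defect $c-1$ on $\cQ$. It satisfies \eqref{eq:normal}, so $\widetilde E(\cQ[\Phi])=0$ by induction.

\vskip3pt
\emph{Step 3.} By (K1), it remains to see that $\cC[\Phi]\to\cB[\Phi]\to\cQ[\Phi]$ is exact. For $Y\in\cB$, the $\cB[\Phi]$-module $\cQ[\Phi](-,Y)$ is acyclic on $\cC$. So we must check that the fibre $J$ of $\cB[\Phi](-,Y)\to\cQ[\Phi](-,Y)$ lies in the localizing subcategory generated by the objects of $\cC$. The corresponding statement holds for the restriction $J|_\cB$, which is the sum of the fibres of $\cB(-,\Phi^nY)\to\cQ(-,\Phi^nY)$. It also holds for $\Phi(J|_\cB)$. Like any module over a tensor category, $J$ is the cone of a map between the modules induced from $\Phi(J|_\cB)$ and from $J|_\cB$. This completes the proof.
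\end{proof}

The next lemma is a form of Waldhausen's theorem on Nil terms \cite{Wal78}; see \cite{LT23} for ring spectra. We include the argument. The auxiliary grading of $\cE=\cC\ltimes M[-1]$ puts $M$ in degree one.

\begin{lemma}\label{lem:Nil}
We have $\widetilde E(\cE)\simeq\widetilde E(\cC[\Phi])[-1]$.
\end{lemma}

\begin{proof}
Let $\cK$ consist of two copies $\{X_0\}$ and $\{X_1\}$ of $\cC$, with $\cK(X_0,Y_1)=\cC(X,Y)\oplus M(X,Y)$ and $\cK(X_1,Y_0)=0$. Let $Z_X$ be the cone of $1\colon X_0\to X_1$. Sending $(f,h)$ to $\left(\begin{smallmatrix}f[1]&0\\ \pm h&f\end{smallmatrix}\right)$ gives a quasi-equivalence from $\cE$ to the full subcategory of the $Z_X$.

The evident functor $\cK\to\cC[\Phi]$ kills every $Z_X$. Filter the restriction of $\cC[\Phi](-,Y)$ to $\cK$ by taking the summands with $n\leq r$ on the objects $X_1$, and those with $n\leq r+1$ on the objects $X_0$. The term for $r=0$ is $Y_1$, and the subsequent quotients are quasi-isomorphic to $Z_{\Phi^rY}$. Hence this restriction is the localization of $Y_1$ away from the $Z_X$, and $\per\cE\to\per\cK\to\per\cC[\Phi]$ is exact.

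The same sequence formed with $M=0$ maps to this one, and its outer terms are $\per\cC$. On the middle terms $E$ gives an equivalence, since both have a semiorthogonal decomposition into two copies of $\per\cC$. Now apply (K1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
By Proposition~\ref{prop:additive}(1), $\cN=H^0\End(\cC,\Phi)$. This category has split idempotents, because $\End(\cC,\Phi)$ is a homotopy pullback of $\cC$ and its category of arrows over $\cC\times\cC$. So $K_0(\cN)=K_0(\cE)$. By Proposition~\ref{prop:Goodwillie}, Lemma~\ref{lem:Nil} and (K3),
\begin{equation}\label{eq:K0}
K_0(\cN)\otimes\QQ\ \cong\ (K_0(\cC)\otimes\QQ)\ \oplus\ \bigoplus_{n\geq1}\HC_{-1}(\cE)_{(n)},
\end{equation}
where $(n)$ denotes the auxiliary degree. Connes' complex shows that $\HC_{-1}(\cE)_{(1)}=\HH_{-1}(\cC,M[-1])=\HH_0(\cC,\Phi)$. Let $\pi$ be the projection of \eqref{eq:K0} onto this summand.

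We claim that $\pi[X,x]=\pm[x]$, with a fixed sign. The image of $[X,x]$ in Hochschild homology is the class of the identity of $(X,x)$. Consider the normalized Hochschild complex of $\cE$ modulo auxiliary degrees $\geq2$. It receives a chain map from that of $\End(\cC,\Phi)$, namely
\[
a_0[a_1|\cdots|a_r]\longmapsto a_0[a_1|\cdots|a_r]+\sum_{j=0}^r\pm\,a_0[a_1|\cdots|a_j|x_j|a_{j+1}|\cdots|a_r],
\]
where $x_j$ is the structure map of the source of $a_j$. This is the usual map attached to a twist of the differential \cite{PP12}, and on the subcategory $\cE$ it is the projection. It sends the identity of $(X,x)$ to $1_X\pm1_X[x]=1_X\pm B(x)$. Since $B$ is injective, the claim follows.

Let $\rho$ be the automorphism of $\cE$ which multiplies $M$ by $2$. It acts on the $n$-th summand of \eqref{eq:K0} by $2^n$, so $\pi$ is the cokernel of $\rho-2$. On the other hand, $\rho[X,x]=[X,2x]$. By Proposition~\ref{prop:additive}(2), the universal trace function induces a surjection $t\colon K_0(\cN)\otimes\QQ\to\Tr(\cC,\Phi)$, and $t\rho=2t$. Hence $t$ factors through a surjection $\HH_0(\cC,\Phi)\to\Tr(\cC,\Phi)$. By the claim, following it by the canonical map gives $\pm1$. So both maps are bijective.
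\end{proof}

\section{Weight filtrations and coherent functors}\label{sec:weights}

Theorem~\ref{thm:trace} cannot be applied to $\TT$, which has no enhancement yet. In this section we show that it applies to the derived and stable categories of $\cA={\rm mod}(\TT)$.

\begin{definition}\label{def:filtration}
Let $\TT$ be a Hom-finite pretriangulated category with a Serre functor $S$. A \emph{good filtration} is an increasing sequence of strictly full additive subcategories $\cU_a=\Sigma^a\cU_0$, $a\in\mathbb Z$, closed under extensions, with the following properties.
\begin{enumerate}
\item[(W1)] For each $X$, we have $X\in\cU_a$ and $\Hom(\cU_{-a},X)=0$ for $a\gg0$.
\item[(W2)] There is $c\geq0$ such that each $X$ admits a map $U\to X$, with $U\in\cU_c$, through which all maps from $\cU_0$ to $X$ factor.
\item[(W3)] There are $b\geq0$ and $\varepsilon>1/3$ such that $S\cU_0\subseteq\cU_b$ and $S^{-n}\cU_0\subseteq\cU_{\lfloor b-\varepsilon n\rfloor}$ for all $n\geq0$.
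\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:filtration}
Under the hypotheses of Theorem~\ref{thm:A}, $\TT$ has a good filtration.
\end{lemma}

\begin{proof}
Take $\varepsilon$ strictly between $1/3$ and the lower Serre dimension. There is an integer $b\geq0$ such that
\begin{equation}\label{eq:vanish}
\Hom(G,\Sigma^iS^nG)=0\qquad\text{for } n\geq0\text{ and } i>b-\varepsilon n .
\end{equation}
The bifunctor $\Hom(-,\Sigma^iS^n-)$ takes exact triangles in either variable to exact sequences. So \eqref{eq:vanish} holds for every object $X$ in place of $G$, with a constant depending on $X$. As $3\varepsilon>1$, we get $\Hom(X,\Sigma^{-n}S^{3n}X)=0$ for $n\gg0$. Thus $\TT$ is triangulated by Theorem~\ref{thm:B}. In particular, the extension operation $*$ is associative and $S$ is a triangle functor \cite{BK90}.

Let $\cU_a$ and $\cV_a$ be the closures under extensions and summands of $\{\Sigma^iG\mid i\leq a\}$ and $\{\Sigma^iG\mid i>a\}$. Then $\Hom(\cU_a,\cV_{a+b})=0$, and (W1) follows. Let $\cG$ be the class of finite sums of shifts of $G$. We claim that
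\[
\cG^{*r}\subseteq\cU_{a+(r-1)b}*\cV_a\qquad\text{for all }a\text{ and all }r\geq1 .
\]
This is clear for $r=1$. For $r>1$, an object of $\cG^{*r}$ lies by induction in $W*U*V$ with $W\in\cG$, $U\in\cU_{a+(r-2)b}$ and $V\in\cV_a$. Write $W=U'\oplus V'$ with $U'\in\cU_{a+(r-1)b}$ and $V'\in\cV_{a+(r-1)b}$. Since $\Hom(U,\Sigma V')=0$, we have $U'*V'*U*V\subseteq(U'*U)*(V'*V)$, proving the claim.

Fix $r$ such that every $X$ is a summand of an object of $\cG^{*r}$. For each $a$ we obtain an exact triangle $U\to X\oplus X'\to V\to$ with $U\in\cU_{a+(r-1)b}$ and $V\in\cV_a$. Taking $a=b$ gives (W2). For $X=S^{-n}G$ and $a=\lfloor b-\varepsilon n\rfloor$, we have $\Hom(X,V)=0$ by \eqref{eq:vanish}, so $X$ is a summand of $U$. Hence $S^{-n}\cU_0\subseteq\cU_{\lfloor rb-\varepsilon n\rfloor}$. Since $SG$ lies in some $\cU_a$, (W3) follows.
\end{proof}

From now until the end of Section~\ref{sec:main}, $k$ has characteristic zero and $\TT$ has a good filtration. Let $\cD$ be the dg category of right bounded complexes over $\TT$ with bounded cohomology in $\cA$, and let $\cS=\cD/\TT$ be the dg quotient, with cones adjoined. We view both over $\QQ$. Then $H^0\cD\simeq D^b(\cA)$, and $H^0\cS\simeq\underline\cA$ by \cite{KV87}. Idempotents split in both: in the first by \cite{BS01}, and in the second because $\cA$ is a Krull--Schmidt category.

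\begin{proposition}\label{prop:expanding}
\begin{enumerate}[\rm(1)]
\item For all $i,j\geq0$, the functor $S\Sigma^j[-i]$ is expanding on $\cD$.
\item The functor $S\Sigma[-4]$ is expanding on $\cS$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use homological degrees. Let $\cA_a$ be the class of cokernels in $\cA$ of morphisms in $\cU_a$. By (W1), each module lies in $\cA_a$ and vanishes on $\cU_{-a}$ for $a\gg0$. We make two observations.

(a) Each $N\in\cA_a$ has a resolution whose $n$-th term lies in $\cU_{a-\lfloor n/3\rfloor}$. Indeed, complete a presentation $Y\to Z$ to an exact triangle $X\to Y\to Z\to\Sigma X$. Then $X\in\cU_a$, and we take $\cdots\to\Sigma^{-1}Z\to X\to Y\to Z$.

(b) For each $N$ and $a$, there is a map $N'\to N$ with $N'\in\cA_{a+c}$ which is bijective on $\cU_a$. Indeed, $N$ is a quotient of a representable functor, so (W2) gives a map $U\to N$ with $U\in\cU_{a+c}$ which is surjective on $\cU_a$. Do the same for its kernel to get $U'\to U$, and let $N'$ be the cokernel.

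(1) Choose an integer $\alpha\geq3$ with $\alpha\varepsilon>i$. Let $\cP$ be the extension closure of the objects $N[l]$ with $N\in\cA_a$ and $\alpha a+l\leq0$. Put $a_l=\lfloor1-l/\alpha\rfloor$. By (a), each of these generators is a right bounded complex whose term in degree $n$ lies in $\cU_{a_n}$. Therefore
\begin{equation}\label{eq:perp}
Y\in\cP^\perp\quad\text{whenever $H_l(Y)$ vanishes on $\cU_{a_l}$ for every $l$.}
\end{equation}
Now (C2) follows. For (C1), let $X$ be a complex of modules in degrees $u,\dots,v$. We construct a complex $P$ in the same degrees and a map $\varphi\colon P\to X$, by ascending induction. Given the terms below degree $l$, put
\[
Q_l=\{(p,x)\in P_{l-1}\oplus X_l\mid dp=0,\ \varphi p=dx\}\in\cA .
\]
By (b), choose $(d,\varphi)\colon P_l\to Q_l$ bijective on $\cU_{a_l}$, with $P_l\in\cA_{a_l+c}$. For $u\leq l\leq v$, the module $H_l(\Cone\varphi)$ is a quotient of the cokernel of this map. The only other homology is $H_{v+1}(\Cone\varphi)$, the kernel of $P_v\to Q_v$. So $\Cone\varphi\in\cP^\perp$ by \eqref{eq:perp}. As an iterated extension of the $P_l[l]$, the complex $P$ lies in $\cP[\alpha(c+1)]$. This proves (C1).

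For $\Phi=S\Sigma^j[-i]$, condition (W3) gives $\Phi\cP\subseteq\cP[\alpha(b+j)]$ and $\Phi^{-n}\cP\subseteq\cP[\lfloor\alpha b-(\alpha\varepsilon-i)n\rfloor]$.

(2) Let $\cP$ be the extension closure of $\cA_0$ in $\underline\cA$. It is closed under $[-1]$ by (a). Since $\Sigma N\cong N[3]$ in $\underline\cA$, we have $\cA_a\subseteq\cP[3a]$. Modules vanishing on $\cU_0$ lie in $\cP^\perp$, and (C2) follows. The cone of the map $N'\to N$ in (b), for $a=0$, is an extension of its cokernel and its shifted kernel. It thus lies in $\cP^\perp$, and (C1) holds with defect $3c$. Finally, $\Phi=S\Sigma[-4]$ agrees with $S[-1]$ on isomorphism classes. So $\Phi\cP\subseteq\cP[3b]$ and
\[
\Phi^{-n}\cP\subseteq\cP[\lfloor3b-(3\varepsilon-1)n\rfloor].
\]
As $\varepsilon>1/3$, this shows that $\Phi$ is expanding.
\end{proof}

\section{Lifting the Heller parameter}\label{sec:lift}

In this section we lift the Heller parameter to the Hochschild cohomology of the additive category $\TT$. Bimodules and Hochschild complexes are taken over $\QQ$, unadorned tensor products are over $\TT$, and $(-)^*=\Hom_\QQ(-,\QQ)$. For an autoequivalence $F$ of $\TT$, we also write $F$ for the bimodule $\TT(-,F-)$. Put
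\[
H^{p,q}=\HH^p(\TT,\Sigma^q)=\Hom_{D(\TT^e)}(\TT,\Sigma^q[p]).
\]
A class $\eta\in H^{p,q}$ gives elements $\eta_N=N\lot\eta\in\Ext^p(N,\Sigma^qN)$, natural in $N\in\cA$.

Let $X\xrightarrow{f}Y\xrightarrow{g}Z\xrightarrow{h}\Sigma X$ be an exact triangle and $N=\Coker g$. Then $h$ identifies $N$ with the kernel of $\Sigma f$, and we obtain an exact sequence
\[
0\longrightarrow\Sigma^{-1}N\longrightarrow X\longrightarrow Y\longrightarrow Z\longrightarrow N\longrightarrow0 .
\]
Let $\chi_N\in\Ext^3(N,\Sigma^{-1}N)$ be its class. By (TR2) and (TR3), it is independent of the triangle, it is natural in $N$, and
\begin{equation}\label{eq:anti}
\Sigma(\chi_N)=-\chi_{\Sigma N}.
\end{equation}
This is the Heller parameter once more. The cone of $\chi_N$ in $D^b(\cA)$ is perfect.

\begin{proposition}\label{prop:lift}
\begin{enumerate}[\rm(1)]
\item There is a unique $\mu\in H^{3,-1}$ with $\mu_N=\chi_N$ for all $N\in\cA$.
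\item Multiplication by $\mu$ is a bijection $H^{p,q}\to H^{p+3,q-1}$ for $p\geq1$ and $q\leq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F=S\Sigma^j$ with $j\geq0$. Serre duality gives
\[
F^*(X,Y)=\TT(Y,S\Sigma^jX)^*\cong\TT(\Sigma^jX,Y)\otimes_kk^* .
\]
So $F^*$ is a nonempty direct sum of copies of the bimodule $\Sigma^{-j}$.

\vskip3pt
\emph{Step 1.} We claim that
\begin{equation}\label{eq:HHD}
\HH_i(\cD,F)=0\qquad\text{for }i\geq1 .
\end{equation}
By Theorem~\ref{thm:trace} and Proposition~\ref{prop:expanding}(1), this group is $\Tr(\cD,F[-i])$. If $X$ has its cohomology in cohomological degrees $\geq a$, then any $x\colon X\to FX[-i]$ factors through $\tau^{\geq a+1}X$. By the trace identity, $x$ has the same class as a twisted endomorphism of $\tau^{\geq a+1}X$. Iterating, we find that the class is zero.

\vskip3pt
\emph{Step 2.} We set up the localization sequence with coefficients. For $X\in\cD$, let $X^\vee$ be the complex of left $\TT$-modules $\cD(X,-)$. For a complex $L$ of $\TT$-bimodules, there is a natural map of $\cD$-bimodules
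\begin{equation}\label{eq:IL}
I_L(X,Y):=Y\lot L\lot X^\vee\longrightarrow\cD_L(X,Y):=\RHom_\TT(X,Y\lot L).
\end{equation}
It is a quasi-isomorphism when $Y\lot L$ is perfect. By the Yoneda lemma, the evaluation maps $X^\vee\otimes_\QQ X\to\TT$ induce
\begin{equation}\label{eq:Yoneda}
\HH(\cD,I_L)\simeq\HH(\TT,L).
\end{equation}
For $L=F$, the cone of \eqref{eq:IL} is $\cS(X,FY)$ by \cite{Dri04}. Since $\cS\lot_\cD\cS\simeq\cS$, its Hochschild complex over $\cD$ is $\HH(\cS,F)$. We obtain an exact triangle
\begin{equation}\label{eq:loc}
\HH(\TT,F)\longrightarrow\HH(\cD,F)\longrightarrow\HH(\cS,F)\longrightarrow .
\end{equation}

\vskip3pt
\emph{Step 3.} We prove (1). Take $F=S\Sigma$, and identify modules with their resolutions. The connecting maps of \eqref{eq:IL} and \eqref{eq:loc} give compatible maps
\[
H_4\,\cS(N,FN')\longrightarrow H_3\,I_F(N,N'),\qquad\HH_4(\cS,F)\longrightarrow\HH_3(\TT,F).
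\]
The first is bijective because modules have no negative extensions, and the second by \eqref{eq:HHD}. The functor $\cA\to H^0\cS$ is full and essentially surjective. Hence Theorem~\ref{thm:trace} and Proposition~\ref{prop:expanding}(2) show that the map from the coend
\begin{equation}\label{eq:coend}
\int^{N\in\cA}H_3\,I_F(N,N)\longrightarrow\HH_3(\TT,F)
\end{equation}
is bijective.

We now dualize. Termwise, $(F\otimes X^\vee)^*=X\otimes F^*$, so $I_F(X,Y)^*=\RHom_\TT(Y,X\otimes F^*)$. Also $\HH(\TT,F)^*=\RHom_{\TT^e}(\TT,F^*)$. The map $I_F(X,X)\to\HH(\TT,F)$ is induced by evaluation, so by adjunction its dual is $\eta\mapsto X\lot\eta$. Therefore the dual of \eqref{eq:coend} says that $\eta\mapsto(N\lot\eta)_N$ is a bijection from $\HH^3(\TT,F^*)$ to the natural families of elements of $\Ext^3(N,N\otimes F^*)$. This statement passes to the summand $\Sigma^{-1}$ of $F^*$, and (1) follows.

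\vskip3pt
\emph{Step 4.} We prove (2). Take $F=S\Sigma^{-q}$. View $\mu$ as a map $\Sigma[-3]\to\TT$, and let $L$ be the cone of $\mu\otimes F\colon F\Sigma[-3]\to F$. By (1), $Y\lot L$ is perfect for every module $Y$, and hence for every $Y\in\cD$. So \eqref{eq:IL} and \eqref{eq:Yoneda} give $\HH_i(\TT,L)\cong\HH_i(\cD,\cD_L)$. The latter lies in an exact sequence between $\HH_i(\cD,F)$ and $\HH_{i+2}(\cD,F\Sigma)$, so it vanishes for $i\geq1$ by \eqref{eq:HHD}. Consequently $\mu\otimes F$ induces a bijection
\[
\HH_{p+3}(\TT,F\Sigma)\longrightarrow\HH_p(\TT,F)\qquad\text{for }p\geq1 .
\]
Its dual is precomposition with $\mu$,
\[
\Hom_{D(\TT^e)}(\TT,F^*[p])\longrightarrow\Hom_{D(\TT^e)}(\Sigma[-3],F^*[p]).
\]
Passing to the summand $\Sigma^q$ of $F^*$ gives (2).
\end{proof}

\section{The main result}\label{sec:main}

In this section we build the enhancement out of $\mu$. The method, including the use of the Euler class, is that of Muro \cite{Mur20,Mur22}. Proposition~\ref{prop:lift} takes the place of his finiteness and periodicity hypotheses.

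Let $\Lambda$ be the graded category with $\Lambda^q(X,Y)=\TT(X,\Sigma^qY)$. The identity of $\Sigma X$ gives an invertible element $u\in\Lambda^1(\Sigma X,X)$, and conjugation by $u$ is $\Sigma$. Let $\HH^{p,q}$ be the Hochschild cohomology of $\Lambda$ over $\QQ$ in arity $p$ and internal degree $q$. It is a Gerstenhaber algebra for the total degree, with a bracket of bidegree $(-1,0)$. The derivation $f\mapsto|f|f$ defines the \emph{Euler class} $e\in\HH^{1,0}$, which satisfies $[e,x]=qx$ for $x\in\HH^{p,q}$.

\begin{lemma}\label{lem:Massey}
There is a class $m\in\HH^{3,-1}$ which restricts to $\mu$ on $\TT$ and satisfies $[m,m]=0$. If $z\in\HH^{p,q}$ with $p\geq5$, $q\leq-1$ and $[m,z]=0$, then $z$ lies in the image of $[m,-]$.
\end{lemma}

\begin{proof}
As for a skew Laurent polynomial ring, there is an exact sequence of graded bimodules $0\to\Lambda\otimes\Lambda\to\Lambda\otimes\Lambda\to\Lambda\to0$, whose first map sends $1\otimes1$ to $1\otimes1-u^{-1}\otimes u$. It yields a long exact sequence of $\HH^{*,*}$-modules
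\[
\cdots\longrightarrow H^{p-1,q}\longrightarrow\HH^{p,q}\xrightarrow{\ \res\ }H^{p,q}\xrightarrow{\ 1-(-1)^q\Sigma_*\ }H^{p,q}\longrightarrow\cdots;
\]
compare \cite{Mur20}. Here $\Sigma_*$ is transport of structure, $(-1)^q$ is the Koszul sign, and $\HH^{*,*}$ acts on $H^{*,*}$ through $\res$. By \eqref{eq:anti} and the uniqueness in Proposition~\ref{prop:lift}(1), we have $\Sigma_*\mu=-\mu$. So $\mu$ has a preimage $m$. For any preimage, Proposition~\ref{prop:lift}(2) and the five lemma show that
\begin{equation}\label{eq:period}
m\cdot\colon\HH^{p,q}\longrightarrow\HH^{p+3,q-1}\quad\text{is bijective for }p\geq2,\ q\leq0 .
\end{equation}
Moreover, $[m,-]$ is an odd derivation and $[m,e]=m$. Hence
\begin{equation}\label{eq:Euler}
[m,ex]=mx-e[m,x]\qquad\text{for all }x .
\end{equation}

By \eqref{eq:period}, $[m,m]=my$ with $y\in\HH^{2,-1}$. Both $e$ and $y$ are odd, so $e^2=y^2=0$. The Jacobi identity gives $0=[m,my]=my^2+m[m,y]$, whence $[m,y]=0$. Then $[m,ey]=my$ by \eqref{eq:Euler}, and $[ey,ey]=0$ by the Leibniz rule. Since $\res(e)=0$, we may replace $m$ by $m-\frac12ey$, and then $[m,m]=0$.

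Given $z$ as in the statement, write $z=mx$ using \eqref{eq:period}. Then $m[m,x]=[m,z]=0$, so $[m,x]=0$. By \eqref{eq:Euler}, $z=[m,ex]$.
\end{proof}

\begin{theorem}\label{thm:general}
Let $\TT$ be a Hom-finite pretriangulated category over a field of characteristic zero, with a Serre functor and a good filtration. Then $\TT$ has a dg enhancement over $\QQ$.
\end{theorem}

\begin{proof}
\emph{Step 1.} We construct a minimal $A_\infty$-structure on $\Lambda$ whose operation $m_3$ represents $m$. Let $\partial$ be the Hochschild differential. We need normalized cochains $m_n$ of bidegree $(n,2-n)$, for $n\geq3$, such that
\begin{equation}\label{eq:MC}
\partial m_n+o_n=0,\qquad\text{where }\ o_n=\tfrac12\sum_{i+j=n+2,\ i,j\geq3}[m_i,m_j].
\end{equation}
Choose a cocycle $m_3$ representing $m$. Since $[m,m]=0$, we can choose $m_4$.

Let $n\geq5$, and suppose that $m_3,\dots,m_{n-1}$ satisfy their equations. Let $\omega$ be their sum and $\kappa=\partial\omega+\frac12[\omega,\omega]$. The component of $\kappa$ of lowest arity is $o_n$, of arity $n+1$. In arities $n+2$ and $n+3$, the identity $\partial\kappa+[\omega,\kappa]=0$ says that $o_n$ is a cocycle and that $[m_3,o_n]$ is a coboundary. By Lemma~\ref{lem:Massey}, $o_n$ is cohomologous to $[m_3,\gamma]$ for a cocycle $\gamma$ of bidegree $(n-1,3-n)$. Replacing $m_{n-1}$ by $m_{n-1}-\gamma$ preserves the earlier equations and makes $o_n$ a coboundary. So we can solve \eqref{eq:MC}. Each operation is altered at most once, so the process defines an $A_\infty$-structure.

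\vskip3pt
\emph{Step 2.} Let $\cL$ be a dg category with this minimal model. The Yoneda functor embeds $\TT=H^0\cL$ as a full subcategory of the algebraic triangulated category $H^0(\per\cL)$, and $u$ identifies $\Sigma$ with $[1]$. Let
\[
\xi\colon\quad X\xrightarrow{f}Y\xrightarrow{g}Z\xrightarrow{h}\Sigma X
\]
be an exact triangle of $\TT$. We compute its Toda bracket $\langle h,g,f\rangle\subseteq\End(\Sigma X)\cong\End(X)$ in $H^0(\per\cL)$, as in \cite{Mur20}. The signs $\pm$ below depend only on conventions, and not on $\xi$.

Toda brackets in a dg category are Massey products. So this bracket is the coset of $\pm m_3(h,g,f)$ modulo
\[
J=\TT(Y,X)\circ f+\Sigma^{-1}h\circ\TT(X,\Sigma^{-1}Z).
\]
The module $N=\Coker h$ has the resolution $\cdots\to X\to Y\to Z\to\Sigma X$. Comparing it with the bar resolution shows that $\mu_N$ is represented by $\pm m_3(h,g,f)\colon X\to X$, followed by the projection $X\to\Sigma^{-1}N$. By definition, $\chi_N$ is represented by this projection, up to sign. Since $\mu_N=\chi_N$, we get $m_3(h,g,f)\equiv\pm1$ modulo $J$. Replacing every $m_n$ by $(-1)^nm_n$ if necessary, we obtain $1\in\langle h,g,f\rangle$ for all $\xi$.

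\vskip3pt
\emph{Step 3.} Complete $f$ to an exact triangle $X\to Y\xrightarrow{i}Z'\xrightarrow{p}X[1]$ in $H^0(\per\cL)$. The relation $1\in\langle h,g,f\rangle$ means that there is $\varphi\colon Z'\to Z$ with $\varphi i=g$ and $h\varphi=p$. By the five lemma, $\Hom(W,\varphi)$ is bijective for all $W\in\TT$. These objects generate $H^0(\per\cL)$ and are closed under shifts, so $\varphi$ is invertible.

Thus the essential image of $\TT$ is a triangulated subcategory, and $\xi$ is exact in it. Conversely, an exact triangle of this subcategory is isomorphic to the completion of its first map in $\TT$. The corresponding full dg subcategory of $\per\cL$ is the required enhancement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:CY}]
The theorem follows from Lemma~\ref{lem:filtration} and Theorem~\ref{thm:general}. If $S^p\cong\Sigma^q$, then $(\Sigma^{-1}S^3)^p\cong\Sigma^{3q-p}$. When $3q\neq p$, Ext-finiteness makes every morphism $X\to\Sigma^{-1}S^3X$ nilpotent, and Theorem~\ref{thm:B} gives part (1) of the corollary. In part (2) the lower Serre dimension is $q/p$, so Theorem~\ref{thm:A} applies.
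\end{proof}

\begin{remark}
If $k$ is algebraic over $\QQ$, then $k\otimes_\QQ k\to k$ is a flat epimorphism. So the Hochschild cohomologies of $\Lambda$ over $k$ and over $\QQ$ agree. The proof of Theorem~\ref{thm:general} can then be carried out with $k$-linear cochains, and it yields a $k$-linear enhancement.
\end{remark}

\section{Examples}\label{sec:ex}

We give three situations in which no enhancement is available in advance.

\begin{example}
Let $V$ be a smooth projective variety of dimension $d\geq1$ over $k$. Equip $(D^b(\operatorname{coh}V),[1])$ with an arbitrary pretriangulated structure. We have $\Sigma^{-1}S^3=-\otimes\omega_V^3[3d-1]$, and $\operatorname{coh}V$ has finite homological dimension. So the structure is triangulated by Theorem~\ref{thm:B}. In particular, no perturbation of the Heller parameter can destroy (TR4) here.

In characteristic zero the structure is algebraic. Indeed, by Schanuel's lemma and Krull--Schmidt cancellation in $\cA$, the isomorphism class of a cone does not depend on the pretriangulated structure. So a strong generator for the standard structure, which exists by \cite{BV03}, is one for the given structure, and Theorem~\ref{thm:A} applies.
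\end{example}

\begin{example}
Let $\TT$ be as in Theorem~\ref{thm:A}, with split idempotents. Let a finite group $\Gamma$ act on $\TT$ by $k$-linear triangle functors; we do not assume that the action lifts to any dg category. The category $\TT^\Gamma$ of equivariant objects is pretriangulated by \cite{Bal11}, and triangulated by \cite{HL26}. We claim that it is algebraic.

Induction is both left and right adjoint to restriction, and every equivariant object is a summand of an induced one. So $\TT^\Gamma$ is Ext-finite, with strong generator $\operatorname{Ind}G$. It has a Serre functor by \cite{BV03,BK90}, and the two adjunctions show that restriction commutes with the Serre functors. Hence
\[
\Hom(\operatorname{Ind}G,\Sigma^iS^n\operatorname{Ind}G)\cong\Hom(G,\Sigma^iS^n\operatorname{Res}\operatorname{Ind}G).
\]
So $\TT^\Gamma$ and $\TT$ have the same lower Serre dimension, and Theorem~\ref{thm:A} applies.
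\end{example}

\begin{example}
Let $\TT$ be as in Theorem~\ref{thm:A}, with split idempotents, and let $G$ be a generator with $\Hom(G,\Sigma^iG)=0$ for $i\neq0$. Keller's Morita theorem \cite[Theorem~3.8]{Kel06}, which requires an algebraic category, now gives a triangle equivalence $\TT\simeq K^b(\operatorname{proj}\End(G))$. So for these categories the tilting theorem follows from (TR1)--(TR3) alone.
\end{example}

\end{document}
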